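\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\ER}{\exists\mathbb{R}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\unsat}{\mathrm{unsat}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eps}{\varepsilon}

\title{Optimal three-query PCPs for polynomial equations over the reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

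\begin{document}
\maketitle

\begin{abstract}
The PCP theorem was recently extended by Stade to the existential theory of the reals: for some constant $c<1$, it is $\ER$-hard to distinguish solvable systems of sparse polynomial equations from systems in which at most a $c$ fraction of the equations can be satisfied. In this work we prove the counterpart of H\aa stad's optimal three-query PCP in this setting.

We show that for every $\eps>0$ it is $\ER$-hard to distinguish solvable systems of equations of the form $x-y=az^2+bz+c$ from systems in which no assignment satisfies an $\eps$ fraction of the equations. One reduction works over all fields of characteristic zero, and over the integers the same gap problem is undecidable. In contrast, with two variables per equation and bounded degree, every constant gap over the reals can be decided in $\NP$. So the number of variables, like the degree, is the smallest possible unless $\NP=\ER$.

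Classical analyses of three-query tests rely on the long code, which is not available when the labels are real numbers. We use tables indexed by integer grids instead, and show that three queries simulate access to an exactly linear function with an arbitrarily small loss in soundness.
\end{abstract}

\tableofcontents

\section{Introduction}

Probabilistically checkable proofs underlie much of what is known about the hardness of approximation. Their theory for $\NP$ was built in two steps. The PCP theorem~\cite{AS,ALMSS} gave \emph{some} constant gap. H\aa stad~\cite{Has} then gave the \emph{best} gap, using only three queries: it is $\NP$-hard to beat a random assignment on nearly satisfiable linear equations in three variables over a finite field. Guruswami and Raghavendra~\cite{GR} extended this to linear equations over the integers and the reals, where it is $\NP$-hard to satisfy even an $\eps$ fraction of the equations.

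Nonlinear equations over the reals appear to be harder than $\NP$. Deciding their solvability is complete for the class $\ER$, which also captures a long list of problems in geometry, game theory and learning~\cite{SCM}. A solution may need algebraic numbers of exponential degree, and so the Boolean PCP theorem does not apply. The first of the two steps above was taken for $\ER$ only this year, by Stade~\cite{Sta}. In this paper we take the second. We describe the problem formally next, and then our results.

\subsection{Polynomial Systems and Gap Problems}

A \emph{system} is a finite nonempty list of polynomial equations with integer coefficients. Repetitions are allowed. For a commutative ring $R$, let $\val_R(\Phi)$ be the largest fraction of the equations of $\Phi$ that one assignment of elements of $R$ satisfies. The \emph{$s$-gap problem} for a class of systems is to distinguish $\val_R(\Phi)=1$ from $\val_R(\Phi)<s$. A reduction to this problem is a PCP whose proof consists of elements of $R$. Its verifier checks one random equation, has perfect completeness and soundness $s$, and makes one query per variable of the equation. Hardness for $\ER$ rules out even \emph{nondeterministic} polynomial-time approximation, unless $\NP=\ER$.

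Baartse and Meer~\cite{BM} gave a PCP theorem in the Blum--Shub--Smale model of real computation. For $\ER$, Stade~\cite{Sta} considers the equations $x=1$, $x+y=z$ and $xy=1$ with variables in $[1/2,2]$, and proves hardness of the $s$-gap problem for some constant $s<1$. He also gives a nondeterministic factor-$2$ approximation algorithm for these equations. Dorfer et al.~\cite{DHKMV} subsequently studied the approximability of several geometric problems in $\ER$.

Soundness can always be lowered by repeating a test, but the number of queries then grows. Can three real queries achieve every soundness $s>0$? Or can some constant fraction of any solvable system of three-variable equations be satisfied by an assignment that an $\NP$ machine can check, as happens for Stade's equations? To our knowledge this was open with any fixed number of queries in place of three.

\subsection{Main Results}

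Our first and main result (Theorem~\ref{thm:main}) shows that \emph{three queries achieve every soundness}. The equations we need have the form $x-y=az^2+bz+c$, with coefficients bounded in terms of the soundness alone. The reduction does not depend on the field. It therefore gives $\ER$-hardness over $\R$, and hardness for Hilbert's Nullstellensatz over $\mathbb{C}$. As a consequence (Corollary~\ref{cor:two}), the nondeterministic approximation threshold for systems of linear and squaring equations is exactly $1/2$. We do not determine the threshold for Stade's particular constraints, which have fixed coefficients and a bounded range.

Our second result (Theorem~\ref{thm:Z}) is a \emph{robust form of Hilbert's tenth problem}. No algorithm can tell whether a system of equations of the above form has an integer solution, or whether every integer point violates $99\%$ of the equations.

Our final result (Theorem~\ref{thm:twovar}) shows, in contrast, that \emph{two queries achieve no gap at all} unless $\NP=\ER$. Every solvable system of bounded degree with two variables per equation has an assignment of polynomial description length that satisfies $99\%$ of the equations. Since linear systems can be solved in polynomial time, neither the degree nor the number of variables in Theorem~\ref{thm:main} can be lowered.

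\subsection{Overview of proofs}
\label{ssec:overview}

\paragraph{Three queries with small soundness.}
As in~\cite{Has,GR}, we compose a repeated two-prover game with an inner verifier. There, a label is encoded by listing the values of all functions on a finite label set. Our labels are vectors over an infinite field, so this encoding is not available. We encode a label $\sigma$ by the values $w(\sigma)$ of the quadratic polynomials $w$ whose coefficients lie in an integer grid. This is a version of the quadratic Hadamard code of~\cite{ALMSS}. Hadamard codes were combined with parallel repetition by Khot~\cite{Kho}, and linear functions on integer grids are the basis of Stade's tester~\cite{Sta}.

Suppose that the table $B$ is a linear function $M$ of $w$, and that $z$ is the claimed value of a linear form $\ell$. For random integers $t_1,t_2,t_3$, the single equation
\[
B(w+t_1\ell^2+t_2\ell+t_3)-B(w)=t_1z^2+t_2z+t_3
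\]
checks at once that $M(\ell)=z$, that $M(\ell^2)=z^2$ and that $M(1)=1$. The difficulty is that a table which passes with small probability need not resemble a linear function. For instance, it may contain terms such as $\lfloor \theta\cdot w\rfloor$.

Our main technical lemma (Lemma~\ref{lem:lin}) says that such tables gain essentially nothing. The values in the proof generate a lattice, and we take the Fourier transform of the \emph{graph} of $B$. A frequency is then a pair $(\theta,\psi)$, where $\theta$ acts on positions and $\psi$ acts on values. Two things now work together. First, since the multipliers $t_j$ range over a long interval, a frequency contributes only through those claims that it respects to very high precision. Second, since $B$ is a function, its Fourier mass is spread exactly uniformly over $\psi$. So $\psi$ is a random hash of the values, whatever the prover does. By Cramer's rule, any inconsistency among the claims is witnessed by one of a bounded list of integer relations, and a random hash detects them all. The claims respected by a typical frequency therefore come from one exactly linear function. Fourier analysis on integer lattices was used for linearity testing in~\cite{GR}. Cramer's rule is used in a similar way, to control dependencies among grid points, in the decoding lower bound of Bafna, Srinivasan and Sudan~\cite{BSS}.

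\paragraph{A constant gap over all fields.}
The two-prover game must start from a constant gap. Over $\R$ this is Stade's theorem. We give a short proof that works over all fields of characteristic zero. Like his, it follows Dinur's gap amplification~\cite{Dinur}, with walks of random length as in~\cite{Rad,Jut}, and tests linearity~\cite{BLR} on a grid that is much larger than the shifts being decoded~\cite{RS,Sta}. This part is an adaptation of known methods.

\paragraph{The integers.}
For undecidability the size of the reduction is irrelevant, and we apply the inner verifier to the whole system. It decodes a rational solution with bounded denominators. Adding high powers of the variables to the system forces these denominators to be $1$.

\paragraph{Two variables per equation.}
Here the equations are the edges of a graph. After deleting a few edges, every component has logarithmic radius. Within a component each variable is an algebraic function of the center, of polynomial degree. So we can slide the center to a value of polynomial complexity without violating any equation.

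\paragraph{Organization.}
Section~\ref{sec:prelims} collects definitions and tools, and Section~\ref{sec:results} states our results. Section~\ref{sec:three} presents the three-query verifier and proves the main theorem, using the constant gap established in Section~\ref{sec:gap}. Section~\ref{sec:Z} treats the integers, and Section~\ref{sec:twovar} treats equations in two variables.

\section{Preliminaries}
\label{sec:prelims}

\subsection{Basic notation}

Throughout, $K$ is a field of characteristic zero and $[n]=\{1,\dots,n\}$. We write $|\Phi|$ for the number of equations of a system, and $\unsat_K(\Phi)=1-\val_K(\Phi)$. The \emph{size} of a system is its bit length. Let $\T=\R/\Z$ and $e(\alpha)=\exp(2\pi i\alpha)$, and let $\|\alpha\|$ be the distance from $\alpha$ to the nearest integer. A \emph{table} is a family of variables, and we use the same letter for the values assigned to them. We identify the integer polynomials of degree at most $2$ in a given set of indeterminates with $\Z^D$, by listing coefficients.

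\subsection{Parabolic and basic equations}

\begin{definition}
An equation is \emph{parabolic} if it has the form $x-y=az^2+bz+c$, where $x,y,z$ are distinct variables and $a,b,c$ are positive integers. A polynomial $q$, and the equation $q=0$, are \emph{basic} if
\[
q=c+\sum_{i=1}^3(a_ix_i^2+b_ix_i)\qquad\text{with integers satisfying}\qquad |c|+\sum_{i=1}^3(|a_i|+|b_i|)\le4 .
\]
A system is parabolic (basic) if all its equations are.
\end{definition}

We always list three distinct variables with a basic equation, adding dummy variables if needed.

\begin{fact}
\label{fac:normal}
Every system can be converted in polynomial time to a basic system that is solvable in exactly the same integral domains of characteristic zero.
\end{fact}

\begin{proof}
Compute each polynomial by a straight-line program, with one variable per gate. This leaves equations $x=0$, $x=1$, $z=x+y$ and $z=xy$. Replace $z=xy$ by $p=x+y$, $p'=p^2$, $x'=x^2$, $y'=y^2$, $s=x'+y'$ and $p'=s+2z$.
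\end{proof}

\subsection{Some basic facts about polynomials on grids}

\begin{fact}[DeMillo--Lipton--Schwartz--Zippel]
\label{fac:SZ}
A nonzero polynomial over $K$ of degree at most $d$ vanishes on at most a $d/L$ fraction of $[L]^k$.
\end{fact}

\begin{fact}
\label{fac:list}
Let $0<\beta\le1$, $L\ge5/\beta^2$ and $A:[L]^k\to K$. At most $2/\beta$ points $b\in K^k$ satisfy $\Pr_\ell[A(\ell)=\langle\ell,b\rangle]\ge\beta$.
\end{fact}

\begin{proof}
Otherwise take $J=\lceil2/\beta\rceil\le3/\beta$ such points. By Fact~\ref{fac:SZ}, any two of their agreement sets meet in density at most $1/L$. So the union of these sets has density at least $J\beta-J^2/(2L)>1$, which is impossible.
\end{proof}

\subsection{Expanders and parallel repetition}

We view a $d$-regular undirected multigraph, possibly with loops, as having $d$ \emph{arcs} out of each vertex.

\begin{fact}[see~\cite{HLW,Dinur}]
\label{fac:exp}
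For some constant $d_0$ and every $n\ge1$, one can construct in polynomial time a $d_0$-regular multigraph on $n$ vertices whose transition matrix has norm at most $1/2$ on mean-zero vectors. In this graph at least $d_0|S|/4$ arcs leave every set $S$ of at most $n/2$ vertices.
\end{fact}

In a \emph{projection game}, a referee samples a pair of questions for a left and a right prover. For each pair of questions and each left answer, at most one right answer is accepted. The value of the game is the best winning probability. In the $k$-fold repetition, $k$ pairs are sampled independently, and the provers must win in all $k$ coordinates.

\begin{theorem}[Rao~\cite{Rao}; this form is from Dinur and Steurer~\cite{DS}]
\label{thm:rep}
If a projection game has value at most $1-\delta$, then its $k$-fold repetition has value at most $(1-\delta^2/16)^k$.
\end{theorem}

The bound does not involve the answer sets. With finitely many questions, a strategy uses only finitely many answers. So the theorem also holds when the answer sets are infinite.

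\section{Results}
\label{sec:results}

Our main result is a gap reduction to parabolic systems.

\begin{theorem}[Three queries achieve every soundness]
\label{thm:main}
There is a deterministic algorithm that, given a system $\Phi$ of size $N$ and an integer $1/\eps\ge2$, outputs a parabolic system $\Psi$ with the following properties for every field $K$ of characteristic zero.
\begin{itemize}
\item (Completeness) If $\val_K(\Phi)=1$, then $\val_K(\Psi)=1$.
\item (Soundness) If $\val_K(\Phi)<1$, then $\val_K(\Psi)<\eps$.
\end{itemize}
The coefficients of $\Psi$ are at most $2^{\polylog(1/\eps)}$, and the running time is $N^{O(\log(1/\eps))}\cdot2^{\polylog(1/\eps)}$.
\end{theorem}

In particular, for every fixed $\eps>0$, the $\eps$-gap problem for parabolic systems over $\R$ is $\ER$-hard. Taking $\eps=1/N$ gives soundness $2^{-(\log|\Psi|)^{\Omega(1)}}$ under quasi-polynomial reductions. Over $\Q$ the gap problem is as hard as Hilbert's tenth problem for $\Q$, whose undecidability was recently announced~\cite{OAI}.

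The theorem also gives a sharp threshold when the linear and nonlinear constraints are kept separate.

\begin{corollary}[The factor $2$ is optimal for linear and squaring equations]
\label{cor:two}
Consider real systems in which every equation is linear or has the form $s=z^2$. The $1/2$-gap problem is in $\NP$, and the $(1/2+\eps)$-gap problem is $\ER$-hard for every $\eps>0$.
\end{corollary}

\begin{proof}
The first part is Stade's argument~\cite{Sta}. In a solvable system, the linear equations have a rational solution of polynomial size, and the zero assignment satisfies the squaring equations. One of the two kinds makes up half of the system.

For the second part, split each equation of the system $\Psi$ of Theorem~\ref{thm:main} into $x-y=as+bz+c$ and $s=z^2$, with a new variable $s$. An assignment that satisfies a $1/2+\eps$ fraction of the new equations satisfies both halves of at least a $2\eps$ fraction of the old ones.
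\end{proof}

Over the integers we prove the following. Here the coefficients may depend on the instance.

\begin{theorem}[The gap problem over $\Z$ is undecidable]
\label{thm:Z}
For every $\eps>0$, no algorithm distinguishes parabolic systems with $\val_\Z=1$ from parabolic systems with $\val_\Z<\eps$.
\end{theorem}

Finally, we show that the third variable is needed.

\begin{theorem}[Two queries achieve no gap]
\label{thm:twovar}
Fix $d\ge1$ and $\eta>0$. For real systems of degree at most $d$ with at most two variables per equation, the $(1-\eta)$-gap problem is in $\NP$.
\end{theorem}

\section{A three-query verifier over any field of characteristic zero}
\label{sec:three}

In this section we prove Theorem~\ref{thm:main}. An informal account is given in Section~\ref{ssec:overview}. We first describe a test for claims about a linear function, then specialize it to polynomials, and finally compose it with a game.

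Fix vectors $g_{ij}\in\Z^D$, for $i\in[n]$ and $j\in[r]$, with entries of absolute value at most $H$, where $H\ge1$ is an integer. Each vector comes with a \emph{claimed value} $c_{ij}\in K$. Let
\[
\alpha^*=\max_M\ \Pr_{i\in[n]}\big[M(g_{ij})=c_{ij}\text{ for all }j\in[r]\big],
\]
where $M$ ranges over the $\Q$-linear maps from $\Q^D$ to $K$.

\paragraph{Parameters.} Given $\eta\in(0,1)$, we set
\begin{equation}
\label{eq:params}
\begin{gathered}
\Delta=D!\,H^D,\qquad N_0=\big(nr(2\Delta+1)\big)^{D+1},\qquad \kappa=\frac{\eta}{8(D+1)\Delta N_0},\\
T=\lceil 2/(\eta\kappa)\rceil,\qquad W=\lceil 8DrTH/\eta\rceil .
\end{gathered}
\end{equation}
Both $\log T$ and $\log W$ are $O(D^2\log(2nrDH/\eta))$. Let $\Omega=[W]^D$ and $\Omega'=\{1-rTH,\dots,W+rTH\}^D$. The test uses a table $B$ on $\Omega$ and a table $B'$ on $\Omega'$.

\paragraph{Test $\mathrm{Lin}$.}
\begin{itemize}
\item Choose $i\in[n]$, $t\in[T]^r$ and $w\in\Omega$ uniformly and independently.
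\item Accept if $B'\big(w+\sum_jt_jg_{ij}\big)-B(w)=\sum_jt_jc_{ij}$.
\end{itemize}

\begin{lemma}[Linearization lemma]
\label{lem:lin}
For all claimed values and all tables $B,B'$ with entries in $K$, Test $\mathrm{Lin}$ accepts with probability at most $\alpha^*+\eta$.
\end{lemma}

We now specialize the test. Let $\mathcal{Q}$ be a list of basic polynomials in $X_1,\dots,X_s$, and let $\Z^D$ be the lattice of integer polynomials of degree at most $2$ in these indeterminates. Let $\Pi$ be a nonempty set of injective maps $\pi:[k]\to[s]$, each with a table $A_\pi$ on $[L]^k$. For $\ell\in[L]^k$ put $\ell_\pi=\sum_j\ell_jX_{\pi(j)}$. We use the parameters~\eqref{eq:params} with $n=|\Pi|L^k$, $r=|\mathcal{Q}|+3$ and $H=4L^2$.

\paragraph{Test $\mathrm{Quad}(\mathcal{Q},\Pi)$.}
\begin{itemize}
\item Choose $\pi\in\Pi$, $\ell\in[L]^k$ and $w\in\Omega$ uniformly, and let $z=A_\pi(\ell)$.
\item Choose $t_1,t_2,t_3$, and $t_q$ for each $q\in\mathcal{Q}$, uniformly from $[T]$.
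\item Accept if
\[
B'\Big(w+t_1\ell_\pi^2+t_2\ell_\pi+t_3+\sum_{q\in\mathcal{Q}}t_qq\Big)-B(w)=t_1z^2+t_2z+t_3 .
\]
\end{itemize}

\begin{observation}
\label{obs:complete}
Every equation checked by Test $\mathrm{Quad}$ is parabolic, with coefficients in $[T]$. If $\sigma$ is a common zero of $\mathcal{Q}$, then $A_\pi(\ell)=\ell_\pi(\sigma)$, $B(w)=w(\sigma)$ and $B'(w)=w(\sigma)$ satisfy all of these equations.
\end{observation}

\begin{lemma}[Decoding lemma]
\label{lem:dec}
Suppose that Test $\mathrm{Quad}(\mathcal{Q},\Pi)$ accepts tables over $K$ with probability $\alpha$. Then there are a $\Q$-linear map $M:\Q^D\to K$ and numbers $p_\pi\in[0,1]$ with $\E_\pi p_\pi\ge\alpha-\eta$, such that the following holds. Whenever $p_\pi>2/L$, the point $b\in K^k$ given by $b_j=M(X_{\pi(j)})$ satisfies:
\begin{enumerate}
\item $M(1)=1$, and $M(q)=0$ for all $q\in\mathcal{Q}$;
\item $M(X_{\pi(j)}^2)=b_j^2$ for all $j\in[k]$;
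\item $\Pr_\ell[A_\pi(\ell)=\langle\ell,b\rangle]\ge p_\pi$.
\end{enumerate}
\end{lemma}

We also need the following starting point, which is proved in Section~\ref{sec:gap}.

\begin{theorem}[Constant gap]
\label{thm:gap}
There are a constant $\gamma>0$ and a polynomial-time map from systems $\Phi$ to basic systems $\Phi_0$ such that, for every field $K$ of characteristic zero, $\Phi_0$ is solvable in $K$ if $\Phi$ is, and $\unsat_K(\Phi_0)\ge\gamma$ otherwise.
\end{theorem}

We first derive the main theorem from these statements.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi_0$ be given by Theorem~\ref{thm:gap}, and let $m=|\Phi_0|$. Put $\eta=\beta=\eps/4$ and $L=\lceil5/\beta^2\rceil$. Choose $k=O(\log(1/\eps))$ with
\begin{equation}
\label{eq:k}
(1-\gamma^2/144)^k<\eps^2/16 .
\end{equation}

\emph{The reduction.} For every $k$-tuple $v$ of variables of $\Phi_0$, create a table $A_v$ on $[L]^k$. Now let $u=(u_1,\dots,u_k)$ be a $k$-tuple of equations of $\Phi_0$. Take $3k$ distinct indeterminates $X_{j,a}$, for $j\in[k]$ and $a\in[3]$, where $X_{j,a}$ stands for the $a$th variable of $u_j$. Let $\mathcal{Q}_u$ consist of the polynomials of $u_1,\dots,u_k$, written in these indeterminates. Let $\Pi$ be the set of the $3^k$ ways to pick one $X_{j,a}$ for each $j$. A choice $\pi\in\Pi$ determines a $k$-tuple $v(u,\pi)$ of variables of $\Phi_0$, and we take $A_\pi=A_{v(u,\pi)}$. The system $\Psi$ lists all equations of Test $\mathrm{Quad}(\mathcal{Q}_u,\Pi)$ for all $u$, with new tables $B_u,B'_u$ for each $u$.

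We have $D=O(k^2)$, $n=(3L)^k$ and $r=k+3$. Hence $\log T$ and $\log W$ are $\polylog(1/\eps)$, and $\Psi$ has $m^knT^rW^D$ equations. This gives the bounds on the time and the coefficients. Completeness follows from Observation~\ref{obs:complete}.

\emph{The game.} Suppose that $\Phi$ has no solution in $K$. Consider the following projection game. The referee picks a random equation $c+\sum_{i}(a_ix_i^2+b_ix_i)=0$ of $\Phi_0$ and a random index $a\in[3]$. The left prover receives the equation and answers $(y,s)\in K^3\times K^3$. The right prover receives the variable $x_a$ and answers $\zeta\in K$. They win if
\[
c+\sum_{i=1}^3(a_is_i+b_iy_i)=0,\qquad y_a=\zeta,\qquad s_a=\zeta^2 .
\]
A right strategy is an assignment to $\Phi_0$. On an equation that it violates, no left answer wins for all three values of $a$. So the game has value at most $1-\gamma/3$. By Theorem~\ref{thm:rep} and~\eqref{eq:k}, its $k$-fold repetition has value less than $\eps^2/16$.

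\emph{Soundness.} Suppose that some assignment in $K$ satisfies at least an $\eps$ fraction of $\Psi$. Apply Lemma~\ref{lem:dec} to each $u$, obtaining $M_u$ and numbers $p_{u,\pi}$. Their average is at least $3\eps/4$. So at least an $\eps/2$ fraction of the pairs $(u,\pi)$ have $p_{u,\pi}\ge\beta>2/L$.

In the repeated game, let the left prover answer $y_{j,a}=M_u(X_{j,a})$ and $s_{j,a}=M_u(X_{j,a}^2)$. Let the right prover, on question $v$, answer a random element of
\[
\mathcal{L}_v=\big\{b\in K^k:\ \Pr_\ell[A_v(\ell)=\langle\ell,b\rangle]\ge\beta\big\},
\]
or answer arbitrarily if this set is empty. By Fact~\ref{fac:list}, $|\mathcal{L}_v|\le2/\beta$. If $p_{u,\pi}\ge\beta$, then the point $b$ of Lemma~\ref{lem:dec} lies in $\mathcal{L}_{v(u,\pi)}$ by item~3. By items~1 and~2, the provers win in all coordinates when the right prover answers $b$. They therefore win with probability at least $(\eps/2)(\beta/2)=\eps^2/16$. Fixing the random choices gives a deterministic strategy that does as well, a contradiction.
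\end{proof}

The two lemmas are proved in the next two subsections.

\subsection{Proof of the Linearization Lemma (Lemma~\ref{lem:lin})}

The entries of $B$ and $B'$, together with the claimed values, generate an additive subgroup of $K$. It is finitely generated and torsion-free, so we may identify it with $\Z^\nu$ for some $\nu$. None of the estimates below depends on $\nu$.

Let $F,F':\Z^{D+\nu}\to\{0,1\}$ be the indicator functions of the graphs of $B$ and $B'$. For $\xi=(\theta,\psi)\in\T^D\times\T^\nu$, let $\widehat F(\xi)=\sum_pF(p)e(-\xi\cdot p)$, and define $\widehat{F'}$ likewise. Put $z_{ij}=(g_{ij},c_{ij})\in\Z^{D+\nu}$. For fixed $i$ and $t$, the number of $w\in\Omega$ on which the test accepts is $\sum_pF(p)F'(p+\sum_jt_jz_{ij})$. By Fourier inversion, the acceptance probability is
\begin{equation}
\label{eq:acc}
\alpha=\frac1{|\Omega|}\int\overline{\widehat F(\xi)}\,\widehat{F'}(\xi)\,\varphi(\xi)\,d\xi,
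\qquad\text{where}\qquad
\varphi(\xi)=\E_{i\in[n]}\prod_{j=1}^r\E_{t_j\in[T]}e(t_j\,\xi\cdot z_{ij}).
\end{equation}

For each fixed $\psi$ we have $\widehat F(\theta,\psi)=\sum_{w\in\Omega}e(-\psi\cdot B(w))\,e(-\theta\cdot w)$. Parseval's identity in $\theta$ gives $\int|\widehat F(\theta,\psi)|^2d\theta=|\Omega|$, and similarly for $F'$. Hence, for \emph{every} $\psi$,
\begin{equation}
\label{eq:flat}
\frac1{|\Omega|}\int_{\T^D}|\widehat F(\theta,\psi)|\,|\widehat{F'}(\theta,\psi)|\,d\theta
\le\Big(\frac{|\Omega'|}{|\Omega|}\Big)^{1/2}
=\Big(1+\frac{2rTH}{W}\Big)^{D/2}\le e^{\eta/8}\le1+\frac\eta3 .
\end{equation}

Next we bound $\varphi$. Let
\[
I(\xi)=\big\{i\in[n]:\ \|\xi\cdot z_{ij}\|\le\kappa\text{ for all }j\in[r]\big\}.
\]
Summing a geometric series gives $|\E_{t\in[T]}e(tx)|\le1/(2T\|x\|)$. So each $i\notin I(\xi)$ contributes a product of absolute value at most $1/(2T\kappa)\le\eta/4$, and
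\begin{equation}
\label{eq:phi}
|\varphi(\xi)|\le\frac{|I(\xi)|}{n}+\frac\eta4 .
\end{equation}

A \emph{short relation} is an integer array $(\lambda_{ij})$ with $\sum\lambda_{ij}g_{ij}=0$ that has at most $D+1$ nonzero entries, each of absolute value at most $\Delta$. There are at most $N_0$ short relations. The \emph{defect} of $\lambda$ is $c(\lambda)=\sum\lambda_{ij}c_{ij}\in\Z^\nu$. Call $\psi$ \emph{bad} if some short relation $\lambda$ has
\[
c(\lambda)\ne0\qquad\text{and}\qquad\|\psi\cdot c(\lambda)\|\le(D+1)\Delta\kappa .
\]
For $c\ne0$ and uniform $\psi$, the point $\psi\cdot c$ is uniform in $\T$. So the set of bad $\psi$ has measure at most $2(D+1)\Delta\kappa N_0=\eta/4$.

\begin{claim}
\label{clm:exact}
If $\psi$ is not bad, then $|I(\theta,\psi)|\le\alpha^*n$ for every $\theta$.
\end{claim}

\begin{proof}
Write $\xi=(\theta,\psi)$ and $I=I(\xi)$. Let $\lambda$ be a short relation supported on $I\times[r]$. Since $\sum\lambda_{ij}g_{ij}=0$, the terms involving $\theta$ cancel, and
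\[
\|\psi\cdot c(\lambda)\|=\Big\|\sum\lambda_{ij}\,\xi\cdot z_{ij}\Big\|\le(D+1)\Delta\kappa .
\]
As $\psi$ is not bad, $c(\lambda)=0$.

Now choose a maximal linearly independent subfamily of $(g_{ij})_{i\in I,j\in[r]}$. Let $M:\Q^D\to K$ be a $\Q$-linear map that sends each chosen vector to its claimed value. Let $g_{ij}$ be any other member of the family. Apply Cramer's rule to a nonsingular maximal square submatrix of the chosen vectors. It gives a relation between $g_{ij}$ and the chosen vectors in which $g_{ij}$ has a nonzero coefficient, and every coefficient is a determinant of absolute value at most $D!\,H^D$. This relation is short, so its defect is zero. Dividing by the coefficient of $g_{ij}$, which is invertible in $K$, gives $M(g_{ij})=c_{ij}$. Thus $M$ matches all the claims of every $i\in I$.
\end{proof}

By~\eqref{eq:phi} and Claim~\ref{clm:exact}, we have $|\varphi|\le\alpha^*+\eta/4$ when $\psi$ is not bad. For bad $\psi$ we use $|\varphi|\le1$. Integrating~\eqref{eq:acc} first over $\theta$, by~\eqref{eq:flat}, and then over $\psi$, we obtain
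\[
\alpha\le\Big(1+\frac\eta3\Big)\Big(\alpha^*+\frac\eta4+\frac\eta4\Big)\le\alpha^*+\eta .
\]
This proves the lemma. \qed

\subsection{Proof of the Decoding Lemma (Lemma~\ref{lem:dec})}

Once the tables $A_\pi$ are fixed, Test $\mathrm{Quad}$ is an instance of Test $\mathrm{Lin}$. The index $i$ is the pair $(\pi,\ell)$. Its vectors are $\ell_\pi^2$, $\ell_\pi$, $1$ and the members of $\mathcal{Q}$. Their claimed values are $A_\pi(\ell)^2$, $A_\pi(\ell)$, $1$ and zeros. Let $M$ attain $\alpha^*$, and let $p_\pi$ be the fraction of $\ell$ for which $M$ matches all the claims of $(\pi,\ell)$. By Lemma~\ref{lem:lin}, $\E_\pi p_\pi=\alpha^*\ge\alpha-\eta$.

Suppose that $p_\pi>2/L$. Item~1 holds because $p_\pi>0$, and item~3 holds because $M(\ell_\pi)=\langle\ell,b\rangle$. The expression $M(\ell_\pi^2)-M(\ell_\pi)^2$ is a polynomial of degree at most $2$ in $\ell$, with coefficients in $K$. It vanishes on more than a $2/L$ fraction of $[L]^k$, so it is zero by Fact~\ref{fac:SZ}. Its coefficient of $\ell_j^2$ is $M(X_{\pi(j)}^2)-b_j^2$, which gives item~2. \qed

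\section{A constant gap over any field of characteristic zero}
\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. A \emph{$(k,r)$-graph} $G$ is a directed multigraph in which each edge carries $r$ basic polynomials in indeterminates $X_1,\dots,X_k,Y_1,\dots,Y_k$. A labelling gives each vertex a point of $K^k$. An edge is satisfied if its polynomials vanish when $X$ is the label of its tail and $Y$ is the label of its head. Let $\unsat_K(G)$ be the least fraction of violated edges.

Neither of the following two constructions depends on $K$.

\begin{lemma}[Powering lemma]
\label{lem:power}
There is an absolute constant $c_1\in(0,1)$ such that for every $t\ge1$ there are $k,r$ and a polynomial-time map from basic systems $\Phi$ to $(k,r)$-graphs $G$ with $O_t(|\Phi|)$ edges, with the following properties. If $\Phi$ is solvable in $K$, then $\unsat_K(G)=0$. In general, $\unsat_K(G)\ge c_1\min\{t\cdot\unsat_K(\Phi),1\}$.
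\end{lemma}

\begin{lemma}[Composition lemma]
\label{lem:comp}
For all $k,r$ there is a polynomial-time map from $(k,r)$-graphs $G$ to basic systems $\Phi'$, with $O_{k,r}(1)$ equations per edge, with the following properties. If $\unsat_K(G)=0$, then $\Phi'$ is solvable in $K$. In general, $\unsat_K(\Phi')\ge\unsat_K(G)/700$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Fact~\ref{fac:normal} we may assume that $\Phi$ is basic. Take $t=\lceil1400/c_1\rceil$ and $\gamma=c_1/700$. The two lemmas together map a basic system $\Phi$ to a basic system $\Phi'$ with $|\Phi'|=O(|\Phi|)$. They preserve solvability, and give $\unsat_K(\Phi')\ge\min\{2\,\unsat_K(\Phi),\gamma\}$. An unsolvable system has $\unsat_K(\Phi)\ge1/|\Phi|$, so $\lceil\log_2|\Phi|\rceil$ rounds suffice. The final system has polynomial size.
\end{proof}

\subsection{Proof of the Powering Lemma (Lemma~\ref{lem:power})}

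Let $m=|\Phi|$. We first build a regular graph $G_1$ whose vertices are the $m$ equations. For each variable $x$, place an expander from Fact~\ref{fac:exp} on the equations that contain $x$. Place one more expander on all $m$ vertices. The union has degree $d=4d_0$, and its transition matrix $P$ has norm at most $7/8$ on mean-zero vectors.

Label each vertex by a triple, which holds its own copies of its three variables. The constraint of an arc $(u,v)$ is that the triple of $u$ satisfies the equation $u$ and, if the arc belongs to the expander of $x$, that the two copies of $x$ agree.

\begin{claim}
\label{clm:prep}
Every labelling of $G_1$ violates at least a fraction $\unsat_K(\Phi)/17$ of the arcs.
\end{claim}

\begin{proof}
Suppose that $V$ arcs are violated. Give each variable the most frequent value among its copies. Any other value is held by at most half of the copies, so by Fact~\ref{fac:exp} at most $4V/d_0$ copies disagree with this assignment in total. At most $V/d$ triples violate their own equation. Hence $m\cdot\unsat_K(\Phi)\le4V/d_0+V/d=17V/d$.
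\end{proof}

The graph $G$ has the same vertices as $G_1$. The label of $w$ contains a triple for every vertex $v$ within distance $t-1$ of $w$, which we call the \emph{opinion} of $w$ about $v$. After padding, $k=3d^t$.

To sample an edge of $G$, choose $h\in[2t-1]$ uniformly and take a uniformly random walk $v_0,\dots,v_h$ in $G_1$. The edge goes from $v_0$ to $v_h$. Call step $s$ \emph{tested} if $s-1\le t-1$ and $h-s\le t-1$. For every tested step, the edge requires that the opinion of $v_0$ about $v_{s-1}$ and the opinion of $v_h$ about $v_s$ satisfy the constraint of that arc. After padding with zeros, these are $r=4t$ basic polynomials. Repeating each walk of length $h$ exactly $d^{2t-1-h}$ times realizes this distribution with $O_t(m)$ edges. A solution of $\Phi$ gives opinions that satisfy every edge.

Now fix any labelling of $G$. Let $\mu_v$ be the distribution of the opinion about $v$ held by the endpoint of a random walk from $v$, whose length is uniform in $\{0,\dots,t-1\}$. For an arc $e=(u,v)$, let $p_e$ be the probability that independent samples from $\mu_u$ and $\mu_v$ violate $e$. Let $\mathcal{F}$ be the set of arcs with $p_e\ge1/10$, and let $f=|\mathcal{F}|/(dm)$.

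\begin{claim}
\label{clm:F}
$f\ge\unsat_K(\Phi)/(17(2d+1))$.
\end{claim}

\begin{proof}
Let $\sigma(v)$ consist of a most likely value of each coordinate under $\mu_v$. Call $v$ \emph{firm} if each of these three values has probability at least $9/10$. If $v$ fails this for its copy of $x$, then the arcs out of $v$ in the expander of $x$ lie in $\mathcal{F}$. So at most $|\mathcal{F}|$ vertices are not firm. An arc between firm vertices that $\sigma$ violates has $p_e\ge(7/10)^2$, and so lies in $\mathcal{F}$. Hence $\sigma$ violates at most $(2d+1)|\mathcal{F}|$ arcs, and Claim~\ref{clm:prep} applies.
\end{proof}

For a random edge of $G$, let $Z$ count the tested steps whose arc is in $\mathcal{F}$ and whose requirement fails. The pairs $(h,s)$ with $s$ tested correspond bijectively to the pairs $(i,j)=(s-1,h-s)\in\{0,\dots,t-1\}^2$. Given $(i,j)$ and the arc $(u,v)$ at step $s$, the vertices $v_0$ and $v_h$ are the endpoints of independent walks of lengths $i$ from $u$ and $j$ from $v$. Therefore
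\[
\E Z=\frac{t^2}{2t-1}\cdot\frac1{dm}\sum_{e\in\mathcal{F}}p_e\ge\frac{tf}{20}.
\]

For the second moment, extend the walk to $2t-1$ steps and bound $Z$ by the number of steps in $\mathcal{F}$. Let $a(v)$ and $b(v)$ be the fractions of the arcs into and out of $v$ that lie in $\mathcal{F}$. Both functions take values in $[0,1]$ and have mean $f$. So steps $s<s'$ both lie in $\mathcal{F}$ with probability
\[
\E_v\big[a(v)\,(P^{s'-s-1}b)(v)\big]\le f^2+(7/8)^{s'-s-1}f .
\]
Summing gives $\E Z^2\le34tf+4t^2f^2$. If $f>0$, the edge is violated with probability at least
\[
\Pr[Z>0]\ge\frac{(\E Z)^2}{\E Z^2}\ge\frac{\min\{tf,1\}}{400\cdot38}.
\]
Together with Claim~\ref{clm:F}, this proves the lemma. \qed

\subsection{Proof of the Composition Lemma (Lemma~\ref{lem:comp})}

Give every vertex $v$ a table $A_v$ on $[4]^k$. Let $\Z^D$ be the lattice of integer polynomials of degree at most $2$ in $X,Y$. Write $\ell(X)=\sum_i\ell_iX_i$, and define $\ell(Y)$ likewise. Choose $H=H(k,r)$ so that the box $S=\{-H,\dots,H\}^D$ contains all the shifts of $w$ in tests 2--5 below. Let $W=50DH$ and $\Omega=\{-W,\dots,W\}^D$. Adding a fixed element of $S$ to a uniform point of $\Omega$ leaves $\Omega$ with probability at most $0.01$.

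An edge $(u,v)$ with polynomials $q_1,\dots,q_r$ gets its own table $B$ on $\{-2W,\dots,2W\}^D$, and the following seven tests. Here $w,g\in\Omega$, $\ell\in[4]^k$ and $s\in[4]^r$ are uniform.
\begin{enumerate}
\item $B(w+g)=B(w)+B(g)$.
\item $B(w+\ell(X))-B(w)=A_u(\ell)$, and the same test with $Y$ and $v$.
\item $B(w+\ell(X)^2)-B(w)=A_u(\ell)^2$, and the same test with $Y$ and $v$.
\item $B(w+1)-B(w)=1$, where the shift is the constant polynomial $1$.
\item $B(w+\sum_js_jq_j)-B(w)=0$.
\end{enumerate}
All these equations are basic. We repeat them so that the seven tests have equal weight, and let $\Phi'$ be the union over all edges. If a labelling satisfies $G$, then evaluating all polynomials at the labels solves $\Phi'$.

Conversely, fix an assignment to $\Phi'$. Label $v$ by a point $b_v\in K^k$ that maximizes $\Pr_\ell[A_v(\ell)=\langle\ell,b_v\rangle]$. It suffices to show that an edge $(u,v)$ is satisfied whenever each of its seven tests fails with probability at most $0.01$.

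Fix $h\in S$. With probability at least $0.96$ over $w,g\in\Omega$, both $(w,g+h)$ and $(w+h,g)$ lie in $\Omega^2$ and pass test~1. In that case $B(w+h)-B(w)=B(g+h)-B(g)$. Fixing $g$, we find a value $M(h)$ with
\begin{equation}
\label{eq:M}
\Pr_{w\in\Omega}[B(w+h)-B(w)=M(h)]\ge0.96 .
\end{equation}
Suppose that $h,h',h+h'\in S$. By a union bound, some $w$ has $w+h\in\Omega$ and satisfies the event in~\eqref{eq:M} for each of $(w,h)$, $(w+h,h')$ and $(w,h+h')$. Hence $M(h+h')=M(h)+M(h')$. Moving through $S$ by unit steps shows that $M$ is the restriction of a linear map on $\Z^D$.

Now combine~\eqref{eq:M} with the other tests. Test~4 gives $M(1)=1$. By test~5, $\sum_js_jM(q_j)=0$ for at least $95\%$ of the $s$, so every $M(q_j)$ is zero by Fact~\ref{fac:SZ}. By test~2, $A_u(\ell)=M(\ell(X))$ for at least $95\%$ of the $\ell$. Then $\langle\ell,b_u\rangle=M(\ell(X))$ for at least $90\%$ of the $\ell$, and so $M(X_i)=(b_u)_i$ for all $i$. By tests~2 and~3, $M(\ell(X)^2)=M(\ell(X))^2$ for at least $90\%$ of the $\ell$, and so $M(X_i^2)=(b_u)_i^2$ by Fact~\ref{fac:SZ}. The same holds for $Y$ and $v$. Basic polynomials have no mixed monomials, so $q_j(b_u,b_v)=M(q_j)=0$ for every $j$. \qed

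\section{Undecidability over the integers}
\label{sec:Z}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
We may assume that $\eps<1$ is rational. By the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Mat} and Fact~\ref{fac:normal}, it is undecidable whether a basic system $\Phi$ is solvable in $\Z$.

Choose $s$ with $2^{2^s}>4/\eps$. For each variable $x=x^{(0)}$ of $\Phi$, add variables $x^{(1)},\dots,x^{(s)}$ and the equations $x^{(i+1)}=(x^{(i)})^2$. Let $\mathcal{Q}$ be the resulting list of basic polynomials, in $k$ variables. Let $\Psi$ be the system of equations of Test $\mathrm{Quad}(\mathcal{Q},\{\mathrm{id}\})$, with $\eta=\eps/2$ and $L>4/\eps$. It is parabolic and computable from $\Phi$. By Observation~\ref{obs:complete}, it has an integer solution if $\Phi$ does.

Suppose that an integer assignment satisfies at least an $\eps$ fraction of $\Psi$. Apply Lemma~\ref{lem:dec} with $K=\Q$. We have $p_{\mathrm{id}}\ge\eps/2>2/L$. By items~1 and~2, the point $b\in\Q^k$ is a common zero of $\mathcal{Q}$. By item~3, $\langle\ell,b\rangle$ is an integer for at least an $\eps/2$ fraction of $\ell\in[L]^k$.

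If some variable $x$ of $\Phi$ has a non-integer value in $b$, then the coordinate $b_j$ corresponding to $x^{(s)}$ has denominator $d\ge2^{2^s}$. Fix all coordinates of $\ell$ except $\ell_j$. The values of $\ell_j$ that make $\langle\ell,b\rangle$ an integer lie in one residue class modulo $d$. They form at most a fraction $1/d+1/L<\eps/2$ of $[L]$, a contradiction. So $b$ gives an integer solution of $\Phi$.
\end{proof}

\section{Impossibility of a gap with two variables per equation}
\label{sec:twovar}

In this section we prove Theorem~\ref{thm:twovar}. Hidden constants may depend on $d$ and $\eta$. Let $\Phi$ be a system of size $N$. Call a nonzero integer polynomial \emph{short} if its degree and the bit lengths of its coefficients are $N^{O(1)}$. Call a real number \emph{short} if it is a root of a short univariate polynomial. The exponent will be enlarged a bounded number of times.

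We use the following standard facts~\cite{BPR,Mah}. A factor $F$ of a nonzero integer polynomial $P$ in a bounded number of variables has $\|F\|_1\le2^{O(\deg P)}\|P\|_1$, where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. The real roots of a short polynomial have absolute value at most $2^{N^{O(1)}}$ and are separated by at least $2^{-N^{O(1)}}$. A short number can be specified by its polynomial and an isolating interval. Given two such specifications, one can check in polynomial time that they are valid and whether the two numbers satisfy a given equation of $\Phi$.

It therefore suffices to show that if $\Phi$ has a real solution $\sigma$, then some assignment of short numbers satisfies a $1-\eta$ fraction of $\Phi$. Discard the equations $0=0$, and replace every other polynomial by an irreducible factor that vanishes at $\sigma$. The equations that still involve two variables are the edges of a multigraph on the variables.

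We partition this graph by ball growing~\cite{Awe}. Pick a vertex, and grow a ball around it until the number of edges leaving the ball is at most $\eta$ times the number inside. Remove the ball and repeat. While a ball grows, the number of edges inside it increases by a factor of more than $1+\eta$ at each step. So every ball has radius $O(\log N)$, and at most $\eta|\Phi|$ edges are cut in total. The theorem now follows from the next lemma.

\begin{lemma}
\label{lem:ball}
The equations inside each ball have a real solution consisting of short numbers.
\end{lemma}

\begin{proof}
We first describe an elimination step. Let $p(x,y)$ be an edge, and let $P(z,x)$ be an irreducible integer polynomial that involves $x$. These polynomials are coprime, since $p$ is irreducible and involves $y$. So $\Res_x(P,p)\in\Z[z,y]$ is nonzero. If $P(z_0,x_0)=p(x_0,y_0)=0$, then this resultant has an irreducible factor $P'$ that vanishes at $(z_0,y_0)$. The Sylvester determinant and the bound on factors give
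\[
\deg P'\le2d\deg P,\qquad\log\|P'\|_1\le d\log\|P\|_1+O(N\deg P).
\]
Hence $O(\log N)$ such steps take a short polynomial to a short polynomial. Applying them to polynomials that do not involve $z$ shows:
\begin{quote}
$(*)$ If one coordinate of a solution of the ball is short, then all its coordinates are.
\end{quote}
In particular we are done if the ball contains an equation in one variable, so assume that it does not.

Let $o$ be the center of the ball. Start from $P_o=o-z$, and eliminate along a breadth-first tree. For every variable $x$ we obtain a short irreducible polynomial $P_x(z,x)$ that vanishes at $(\sigma_o,\sigma_x)$. If at some point $P_x$ does not involve $x$, then $\sigma_o$ is short and we are done by $(*)$. So assume that this never happens.

For each edge $p(x,y)$ inside the ball, define
\[
Q_p(z,\omega)=\Res_x\big(P_x(z,x),\ \Res_y(P_y(z,y),\ \omega-p(x,y))\big).
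\]
Up to a nonzero factor in $\Z[z]$, this is the product of $\omega-p(x',y')$ over all roots $x'$ of $P_x$ and $y'$ of $P_y$ in an algebraic closure of $\Q(z)$. So $Q_p$ is nonzero, and it is short. Moreover, $Q_p(z_0,p(x_0,y_0))=0$ whenever $P_x(z_0,x_0)=P_y(z_0,y_0)=0$. Write $Q_p=\omega^{j}Q'_p$, where $Q'_p(z,0)$ is not the zero polynomial.

Let $C(z)$ be the product of all the $Q'_p(z,0)$, and of the leading coefficients and discriminants in $x$ of all the $P_x$. This polynomial is nonzero and short. If $C(\sigma_o)=0$, we are done by $(*)$. Otherwise let $J$ be the maximal open interval around $\sigma_o$ that contains no root of $C$. Over $J$, each $P_x(z,\cdot)$ has constant degree and simple roots. So $\sigma_x$ extends to a continuous real root $\xi_x(z)$ on $J$, and $\xi_o(z)=z$.

For an edge $p$, the continuous function $\omega(z)=p(\xi_x(z),\xi_y(z))$ satisfies $\omega(z)^jQ'_p(z,\omega(z))=0$ on $J$. Its zero set is closed in $J$ and contains $\sigma_o$. It is also open, because $Q'_p(z,0)\ne0$ on $J$. Hence $\omega$ vanishes throughout $J$, and $(\xi_x(z))_x$ solves the ball for every $z\in J$. By the root bounds for $C$, the interval $J$ contains a rational number $z$ of polynomial bit length. By $(*)$, the corresponding solution consists of short numbers.
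\end{proof}

\end{document}
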